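\documentclass{amsart}

\usepackage{amssymb,amsthm}

\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\alb}{\mathsf{X}}
\newcommand{\free}{\Fp\langle\alb\rangle}
\newcommand{\E}{\mathcal{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\arr}{\rightarrow}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{defi}{Definition}

\title[Profinitely rigid $p$-groups]{An uncountable family of
  profinitely rigid $p$-groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every prime $p$ we construct uncountably many infinite finitely
generated residually finite $p$-groups, each of which is determined by
its profinite completion among all finitely generated residually
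finite groups. In particular, an infinite group can be profinitely
rigid without having any infinite linear quotient.
\end{abstract}

\maketitle

\section{Introduction}

The profinite completion $\widehat G$ of a finitely generated group
$G$ carries the same information as the set of isomorphism classes of
finite quotients of $G$, see~\cite[Corollary~3.2.8]{RZ}. When is this
information enough to recover a residually finite group $G$?

The \emph{genus} of $G$ consists of the isomorphism classes of all
finitely generated residually finite groups $\Delta$ with
$\widehat\Delta\cong\widehat G$. The group $G$ is \emph{profinitely
rigid} if its genus has one element. We always use the term in this
absolute sense, with no further restrictions on $\Delta$. Surveys of
the subject can be found in~\cite{Bri,KK}.

Virtually polycyclic groups have finite genus, by a theorem of
F.~J.~Grunewald, P.~F.~Pickel, and D.~Segal~\cite{GPS}. The first
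groups of uncountable genus were found by L.~Pyber~\cite{Pyb}.
V.~Nekrashevych~\cite{Nek} showed that the genus can be uncountable
for a just-infinite group whose finite quotients are all $2$-groups,
and that the completion need not even determine the growth type. More
examples were given in~\cite{NS,KiS,BR}.

It is much harder to prove that a group is rigid. The first rigid
groups containing non-abelian free subgroups are the arithmetic
Kleinian groups of M.~Bridson, D.~B.~McReynolds, A.~Reid, and
R.~Spitler~\cite{BMRS}. Rigidity is also known for lamplighter groups,
solvable Baumslag--Solitar groups, and free metabelian
groups~\cite{Bla,NW,Wyk1,Wyk2}. Proofs for free groups and surface
groups have been announced by Goel, see~\cite[Section~1]{KV}.

All these groups have infinite linear quotients. This is what gives a
first hold on an unknown group $\Delta$ with the same completion, since
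finite quotients control linear representations. A finitely generated
torsion group has no infinite linear quotient over any field, by the
Burnside--Schur theorem. To our knowledge, no infinite group without
infinite linear quotients has been shown to be profinitely rigid.

We construct such groups here. For every prime $p$ we define a family
of finitely generated groups $G_\omega$, $\omega\in\{0,1\}^\infty$,
for which the following statements hold.
\begin{enumerate}
\item Each $G_\omega$ is an infinite residually finite $p$-group,
  i.e., the order of every element is a power of $p$.
\item Each $G_\omega$ is profinitely rigid, and so is each of its
  subgroups of finite index. Moreover, these groups are determined by
  their finite $p$-quotients among all finitely generated
  residually-$p$ groups.
\item The family contains continuum many pairwise non-isomorphic
  groups.
\item Each $G_\omega$ has Kazhdan's property (T), and all its finitely
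  generated subgroups are closed in the profinite topology.
\end{enumerate}
The main result is (2), see Theorem~\ref{th:main}. Together
with~\cite{Nek}, it shows that an infinite pro-$2$ group can be the
profinite completion of exactly one finitely generated residually
finite group, as well as of uncountably many.

The proof combines two properties of $G=G_\omega$. The first is an
approximation property: every homomorphism from a finitely presented
group to $\widehat G$ is a limit of homomorphisms to $G$. We obtain it
by adding sparse relations to a graded algebra. The second is local
rigidity: small deformations of $G$ inside a certain group of operators
are conjugations. It comes from the relation $sx=xs^2$, and it holds no
matter which relations were added. If now
$\widehat\Delta\cong\widehat G$, then we approximate the map from a
finitely presented cover of $\Delta$ to $\widehat G$ by an epimorphism
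onto $G$. Local rigidity shows that the two maps have the same kernel,
so that $\Delta\cong G$.

Producing torsion groups by sparse relations is the method of
E.~S.~Golod~\cite{Gol}. The idea of also using sparse relations to make
finitely generated subgroups closed is due to M.~Ershov and
A.~Jaikin-Zapirain~\cite{EJ2}. We organize the construction as a
forcing argument, in the manner of~\cite{Hod}. The passage from
infinitesimal to local rigidity follows the principle of
A.~Weil~\cite{Wei}, and recovering a ring from commutators of
elementary matrices is classical, see for instance~\cite{KaS}.

Apart from basic facts on profinite groups, the proof of (1)--(3) uses
only the Golod--Shafarevich theorem. Property (T) is deduced from
published results in the last section.

\section{Definition of the family and its properties}

\subsection{Graded modules}

Fix a prime $p$, and let $\free$ be the free associative algebra on the
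alphabet $\alb=\{x_1,x_2,x_3,x_4\}$. A \emph{graded module} is a left
$\free$-module $N=\bigoplus_{j\in\Z}N_j$ such that
$xN_j\subset N_{j+1}$ for all $x\in\alb$ and $j\in\Z$.

\begin{defi}
A graded module $N$ is \emph{non-degenerate} if
$N=\sum_{x\in\alb}xN$, and no non-zero element of $N$ is annihilated by
all $x\in\alb$.
\end{defi}

By induction, both conditions then hold with $\alb$ replaced by the set
$\alb^m$ of words of length $m$, for every $m\ge 1$.

Throughout, $T$ denotes a set of non-zero homogeneous elements of
$\free$ of degree at least two. Its \emph{weight} is
\[\|T\|=\sum_{f\in T}3^{-\deg f}.\]
Fix a representative of every isomorphism class of countable
non-degenerate graded modules, and let $N(T)$ be the direct sum of the
representatives annihilated by $T$. The module $N(T)$ is
non-degenerate. If $T\subset T'$, then $N(T')$ is a direct summand of
$N(T)$.

\begin{lemma}
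\label{lem:nonzero}
If $\|T\|<1/3$, then $N(T)\ne 0$.
\end{lemma}

\begin{proof}
The Golod--Shafarevich theorem~\cite{GS,Ers} states that an algebra
given by $d$ generators and a set $T$ of homogeneous relations of
degree at least two is infinite-dimensional if
$1-d\tau+\sum_{f\in T}\tau^{\deg f}<0$ for some $\tau\in(0,1)$. Taking
$d=4$ and $\tau=1/3$, we see that $B=\free/(T)$ is
infinite-dimensional. Hence there are arbitrarily long words that are
non-zero in $B$. By compactness, there is a sequence $(y_i)_{i\in\Z}$
of letters such that $y_iy_{i+1}\cdots y_j\ne 0$ in $B$ for all
$i\le j$.

Let $M$ be the direct limit of the free left $B$-modules
$Bu_0\arr Bu_1\arr\cdots$, where $u_i$ has degree $-i$ and
$u_{i-1}\mapsto y_iu_i$. Then $M=\sum_{x\in\alb}xM$. The elements of
$M$ annihilated by $\alb^m$ for some $m$ form a graded submodule $M'$.
Since $\alb$ is finite, $M/M'$ is non-degenerate. It is countable and
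annihilated by $T$. It is non-zero, because
$y_{-m}\cdots y_{-1}y_0u_0\ne 0$ in $M$ for every $m$, so that
$u_0\notin M'$.
\end{proof}

From now on we assume that $\|T\|<1/3$.

\subsection{Groups of elementary matrices}

Let $K$ be the algebraic closure of the field $\Fp(\lambda_0)$ of
rational functions. Choose $\lambda_j\in K$, $j\in\Z$, so that
$\lambda_{j+1}=\lambda_j^2$. All $\lambda_j$ are transcendental over
$\Fp$, hence they are pairwise different.

Put $V=K\otimes_{\Fp}N(T)=\bigoplus_jV_j$. It is again a non-degenerate
graded module. For $k\ge 0$ let $\E_k$ be the space of all $K$-linear
operators $f$ on $V$ such that $fV_j\subset V_{j+k}$ for all $j$. We
regard words of length $k$ as elements of $\E_k$.

Let $s\in\E_0$ act on $V_j$ as multiplication by $\lambda_j$. Then
$s^{2^k}$ acts on $V_j$ as multiplication by $\lambda_{j+k}$.
Consequently,
\begin{gather}
\label{eq:shift}
sf=fs^{2^k}\quad\text{for all $f\in\E_k$},\\
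\label{eq:invertible}
s^{2^k}-s^{2^l}\quad\text{is invertible for all $0\le k<l$}.
\end{gather}
Consider the set
\[W=\{x,\ xs,\ xs^2\;:\;x\in\alb\}\subset\E_1.\]
By~\eqref{eq:shift}, the set of products of $m\ge 1$ elements of $W$ is
\begin{equation}
\label{eq:Wm}
W^m=\{vs^t\;:\;v\in\alb^m,\ 0\le t\le 2^{m+1}-2\}.
\end{equation}
Its $\Fp$-linear span $R_m$ is finite.

Let $\A_k$ be the space of $5\times 5$ matrices with entries in $\E_k$.
In the ring of formal series $\prod_{k\ge 0}\A_k$ consider the
multiplicative groups
\[\U_k=1+\prod_{j\ge k}\A_j,\qquad k\ge 1.\]
They are normal in $\U_1$, and we take them as a basis of
neighborhoods of the identity. Two elements of $\U_1$ are congruent
modulo $\U_k$ if and only if they have the same terms of degree less
than $k$. The groups $\U_k$ and $\U_l$ commute modulo $\U_{k+l}$, and
$\U_k/\U_{2k}$ is an abelian group of exponent $p$.

We write $[A,B]=AB-BA$ and $(g,h)=ghg^{-1}h^{-1}$. Let $e_{ij}$ be the
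matrix units, and put $E_{ij}(w)=1+we_{ij}$ for $i\ne j$. We have
$E_{ij}(w)E_{ij}(w')=E_{ij}(w+w')$, and
\begin{equation}
\label{eq:steinberg}
\bigl(E_{ij}(w),E_{ab}(w')\bigr)=
\begin{cases}
1 & \text{if $j\ne a$ and $i\ne b$,}\\
E_{ib}(ww') & \text{if $j=a$ and $i\ne b$.}
\end{cases}
\end{equation}

\begin{defi}
The group $G(T)\le\U_1$ is generated by the matrices $E_{ij}(w)$, where
$i\ne j$ and $w\in W$. Its closure in $\U_1$ is denoted by $P(T)$.
\end{defi}

Let $S_m\le\U_m$ be the group generated by the matrices $E_{ij}(w)$
with $w\in W^m$. By~\eqref{eq:steinberg}, we have $S_m\le S_n$ whenever
$n$ divides $m$. In particular, $S_m\le S_1=G(T)$.

The quotient $(G(T)\cap\U_k)/(G(T)\cap\U_{k+1})$ embeds into the finite
additive group of matrices over $R_k$. Therefore $G(T)$ is
residually-$p$, and $P(T)$ is a pro-$p$ group. The group $G(T)$ is
infinite: by Lemma~\ref{lem:nonzero}, for every $m$ some word
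$v\in\alb^m$ is non-zero on $N(T)$, and then
$E_{12}(v)\in\U_m\setminus\U_{m+1}$.

Let $F$ be the free group on the $240$ symbols $E_{ij}(xs^t)$, where
$i\ne j$, $x\in\alb$, and $t\in\{0,1,2\}$. We denote the image of
$g\in F$ in $G(T)$ by $g_T$. If $T\subset T'$, then restriction to the
summand $K\otimes N(T')$ shows that $g_T\mapsto g_{T'}$ is a well
defined epimorphism $G(T)\arr G(T')$, and that $g_T\in\U_k$ implies
$g_{T'}\in\U_k$.

Elements close to the identity can be killed by relations of small
weight.

\begin{lemma}
\label{lem:kill}
Let $m\ge 2$, and let $Y\subset F$ be a finite set such that
$g_T\in\U_m$ for all $g\in Y$. Then there is $T'\supset T$ such that
$\|T'\|\le\|T\|+150|Y|(2/3)^m$ and $g_{T'}=1$ for all $g\in Y$.
\end{lemma}

\begin{proof}
Let $g\in Y$. Multiply out the corresponding product of elementary
matrices, and move all powers of $s$ to the right
using~\eqref{eq:shift}. Each of the $25$ entries of the term of degree
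$k$ takes the form $\sum_{t<2^{k+1}}f_ts^t$, where $f_t\in\free$ are
homogeneous of degree $k$ and do not depend on $T$. Add to $T$ all the
non-zero $f_t$ with $k\ge m$, for all $g\in Y$. The weight grows by at
most
\[|Y|\sum_{k\ge m}25\cdot 2^{k+1}3^{-k}=150|Y|(2/3)^m.\]
The terms of $g_{T'}-1$ of degree at least $m$ vanish by construction,
and the remaining ones vanish because $g_T\in\U_m$.
\end{proof}

\subsection{Choice of the relations}

\begin{proposition}
\label{pr:family}
There are sets $T_\omega$, $\omega\in\{0,1\}^\infty$, of weight less
than $1/3$, such that the epimorphisms $F\arr G(T_\omega)$ have
pairwise different kernels, and the following holds for
$G=G(T_\omega)$ and $P=P(T_\omega)$.
\begin{enumerate}
\item[(a)] $G$ is a $p$-group.
\item[(b)] If $L\le G$ is finitely generated and $\overline L$ is its
  closure in $P$, then $\overline L\cap G=L$.
\item[(c)] If $\Gamma$ is finitely presented, then for every
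  homomorphism $\phi:\Gamma\arr P$ and every $k$ there is a
  homomorphism $\psi:\Gamma\arr G$ congruent to $\phi$ modulo $\U_k$.
\end{enumerate}
\end{proposition}

\begin{proof}
A \emph{condition} is a pair $(T,\beta)$ with $\|T\|<\beta\le 1/3$. Its
\emph{extensions} are all sets $T'\supset T$, finite or infinite, with
$\|T'\|<\beta$. A condition $(T',\beta')$ is \emph{stronger} than
$(T,\beta)$ if $T'\supset T$ and $\beta'\le\beta$. A condition
\emph{forces} a statement if the statement is true for all its
extensions. Stronger conditions then force it as well.

Properties (a)--(c) amount to the following countable list of
requirements on $T$.
\begin{enumerate}
\item[(A)] For $g\in F$: the order of $g_T$ is a power of $p$.
\item[(B)] For $g\in F$ and a finitely generated subgroup $H\le F$: if
  $g_T$ lies in the closure of the image $H_T$ of $H$, then
  $g_T\in H_T$.
\item[(C)] For a finite presentation
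  $\Gamma=\langle y_1,\ldots,y_r\mid\Sigma\rangle$, elements
  $g_1,\ldots,g_r\in F$, and $k\ge 1$: if there is a homomorphism
  $\phi:\Gamma\arr P(T)$ with $\phi(y_i)\equiv(g_i)_T$ modulo $\U_k$
  for all $i$, then there is such a homomorphism with values in $G(T)$.
\end{enumerate}

We claim that for every condition $(T,\beta)$ and every requirement,
some stronger condition forces the requirement. For (A), note that
$g_T^{p^m}\in\U_{p^m}$, and apply Lemma~\ref{lem:kill} to $g^{p^m}$
with $m$ large.

Requirements (B) and (C) are implications whose conclusions remain true
when $T$ is enlarged. If the hypothesis is false for all extensions of
$(T,\beta)$, then $(T,\beta)$ already forces the requirement.
Otherwise, let $T_1$ be an extension for which the hypothesis is true.
It suffices to find $T_2\supset T_1$ with $\|T_2\|<\beta$ for which the
conclusion is true, since then $(T_2,\beta)$ forces the requirement.

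In case (B), for every $m$ there is $h\in H$ with
$(gh^{-1})_{T_1}\in\U_m$, and we put $Y=\{gh^{-1}\}$. In case (C), for
every $m\ge k$ there are $h_1,\ldots,h_r\in F$ with
$(h_i)_{T_1}\equiv\phi(y_i)$ modulo $\U_m$, and we put
\[Y=\{\sigma(h_1,\ldots,h_r)\;:\;\sigma\in\Sigma\}.\]
In both cases the image of $Y$ in $G(T_1)$ lies in $\U_m$, and $|Y|$ is
bounded independently of $m$. So for large $m$, Lemma~\ref{lem:kill}
gives a set $T_2\supset T_1$ of weight less than $\beta$ that kills
$Y$. Then $g_{T_2}=h_{T_2}$ in case (B), and $y_i\mapsto(h_i)_{T_2}$ is
the required homomorphism in case (C). This proves the claim.

Next we show that for every condition $(T,\beta)$ there are $g\in F$
and two stronger conditions, one forcing the image of $g$ to be
trivial, and the other forcing it to be non-trivial. Take $m\ge 2$ with
$\|T\|+3^{-m}<\beta$. Choose an extension $T_1$ for which the number of
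words of length $m$ that are non-zero on $N(T_1)$ is as small as
possible. This number is positive by Lemma~\ref{lem:nonzero}; let $v$
be one of these words. By minimality, $v$ is non-zero on $N(T')$ for
every extension $T'$ of $(T_1,\beta)$. By~\eqref{eq:steinberg}, there
is $g\in F$ such that $g_{T'}=E_{12}(v)$ for all $T'$. The conditions
$(T\cup\{v\},\beta)$ and $(T_1,\beta)$ are as required.

Enumerate the requirements. Starting from $(\emptyset,1/3)$, define
conditions $(T_z,\beta_z)$ for all finite words $z$ over $\{0,1\}$ as
follows. Split $(T_z,\beta_z)$ into two conditions as in the previous
paragraph, strengthen each of them so that it forces requirement number
$|z|+1$, and then decrease the second coordinates slightly. This gives
$(T_{z0},\beta_{z0})$ and $(T_{z1},\beta_{z1})$, where
$\beta_{z0},\beta_{z1}<\beta_z$.

Let $T_\omega$ be the union of the sets $T_z$ over all beginnings $z$
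of $\omega$. Then $\|T_\omega\|\le\beta_z$ for every beginning $z$, and
the inequality is strict because these $\beta_z$ strictly decrease.
Thus $T_\omega$ is itself an extension of each of the conditions along
$\omega$, so it satisfies all the requirements. If $\omega\ne\omega'$,
then the element $g$ used at their longest common beginning is trivial
in exactly one of the groups $G(T_\omega)$ and $G(T_{\omega'})$.
\end{proof}

We put $G_\omega=G(T_\omega)$. There are only countably many
homomorphisms from $F$ to a given countable group. Therefore each
isomorphism class contains $G_\omega$ for at most countably many
$\omega$, and continuum many classes occur.

\begin{corollary}
\label{cor:csp}
Every subgroup $L$ of finite index in $G_\omega$ contains
$G_\omega\cap\U_m$ for some $m$, and its closure $\overline L$ in
$P(T_\omega)$ is its profinite completion.
\end{corollary}

\begin{proof}
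The group $L$ is finitely generated, hence closed in $G_\omega$ by (b).
Having finite index, it is open. The same applies to every subgroup of
finite index in $L$, so the topology induced on $L$ is the profinite
topology.
\end{proof}

\section{Local rigidity}

In this section $T$ is any set of weight less than $1/3$, and $G=G(T)$.

\subsection{Two lemmas on operators}

Fix $m\ge 1$. Since $V$ is non-degenerate, an operator $f$ is zero if
$fv=0$ for all $v\in\alb^m$, and also if $vf=0$ for all $v\in\alb^m$.
We will use this without further comment.

\begin{lemma}
\label{lem:glue}
Let $Y,Y'\subset\E_m$ be sets containing $\alb^m$. Suppose that maps
$\alpha:Y\arr\E_{m+k}$ and $\beta:Y'\arr\E_{m+k}$ satisfy
$\alpha(w)w'=w\beta(w')$ for all $w\in Y$, $w'\in Y'$. Then there is
$q\in\E_k$ such that
\[\alpha(w)=wq,\qquad\beta(w')=qw'\]
for all $w\in Y$, $w'\in Y'$. Each of these two identities determines
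$q$.
\end{lemma}

\begin{proof}
Every vector of $V$ can be written as $\sum_iw_i'u_i$ with $w_i'\in Y'$
and $u_i\in V$. Define $q\left(\sum_iw_i'u_i\right)=\sum_i\beta(w_i')u_i$.
For every $w\in Y$ we have
\[w\sum_i\beta(w_i')u_i=\alpha(w)\sum_iw_i'u_i.\]
So if $\sum_iw_i'u_i=0$, then $\sum_i\beta(w_i')u_i$ is annihilated by
$\alb^m$, hence is zero. Thus $q$ is well defined. It lies in $\E_k$,
and the same equality gives $wq=\alpha(w)$. Uniqueness follows from
non-degeneracy.
\end{proof}

\begin{lemma}
\label{lem:centralizer}
\begin{enumerate}
\item If $k\ge 1$ and $f,f'\in\E_k$ satisfy $fw=wf'$ for all
  $w\in W^m$, then $f=f'=0$.
\item If $n>m$ and $u\in\U_1$ commutes with $S_m$ modulo $\U_n$, then
  $u\in\U_{n-m}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $v\in\alb^m$ we have $vf's=fvs=vsf'$. Hence $f's=sf'$, that is,
$f'(s-s^{2^k})=0$. By~\eqref{eq:invertible} we get $f'=0$, and then
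$f=0$.

(2) Suppose that the lowest non-zero term $Z$ of $u-1$ has degree less
than $n-m$. Then $[Z,we_{ij}]=0$ for all $i\ne j$ and $w\in W^m$. The
entries of the $j$th column give $Z_{ri}w=0$ for $r\ne i$, and
$Z_{ii}w=wZ_{jj}$. By (1) we get $Z=0$, a contradiction.
\end{proof}

\subsection{Linearized relations}

The next proposition says that every infinitesimal deformation of the
relations~\eqref{eq:steinberg} is inner.

\begin{proposition}
\label{pr:linear}
Let $m,k\ge 1$. Given maps $Z^{ij}:W^m\arr\A_{m+k}$ for all $i\ne j$,
put
\[D^{ij,ab}(w,w')=[Z^{ij}(w),w'e_{ab}]+[we_{ij},Z^{ab}(w')].\]
Suppose that
\begin{enumerate}
\item[(i)] $D^{ij,ab}(w,w')=0$ whenever $j\ne a$ and $i\ne b$;
\item[(ii)] for pairwise different $i,j,b$, the matrix
  $D^{ij,jb}(w,w')$ depends only on $i$, $b$, and the operator $ww'$.
\end{enumerate}
Then there is $Q\in\A_k$ such that $Z^{ij}(w)=[Q,we_{ij}]$ for all
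$i\ne j$ and $w\in W^m$.
\end{proposition}

\begin{proof}
By the Jacobi identity, (i) and (ii) are preserved if we replace
$Z^{ij}(w)$ by $Z^{ij}(w)-[Q,we_{ij}]$ for some $Q\in\A_k$. We call
this \emph{subtracting} $Q$. We will make all $Z^{ij}$ zero by three
subtractions.

Write $Z^{ij}_{ra}(w)$ for the $(r,a)$-entry of $Z^{ij}(w)$. For
$j\ne a$ and $i\ne b$, the $(r,b)$-entry of (i) is
\begin{equation}
\label{eq:entry}
Z^{ij}_{ra}(w)w'-\delta_{ra}w'Z^{ij}_{bb}(w)
+\delta_{ri}wZ^{ab}_{jb}(w')-\delta_{bj}Z^{ab}_{ri}(w')w=0.
\end{equation}

\emph{Step 1: off-diagonal entries.} Let $r\ne a$, $r\ne i$, and
$a\ne j$. Taking $b\notin\{i,j,a\}$ in~\eqref{eq:entry}, we get
$Z^{ij}_{ra}=0$. So every non-zero off-diagonal entry of $Z^{ij}(w)$
lies in row $i$ or in column $j$.

Fix $j\ne a$, and let $i\ne b$ be two of the three remaining indices.
For $r=i$, equation~\eqref{eq:entry} becomes
$Z^{ij}_{ia}(w)w'+wZ^{ab}_{jb}(w')=0$. By Lemma~\ref{lem:glue}, there
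is $q\in\E_k$ such that
\[Z^{ij}_{ia}(w)=-wq,\qquad Z^{ab}_{jb}(w)=qw.\]
The first identity shows that $q$ does not change when we change $b$,
and the second that it does not change when we change $i$. Any two of
the six pairs $(i,b)$ are connected by such changes. Hence $q=q_{ja}$
depends only on $j$ and $a$.

For $Q=\sum_{j\ne a}q_{ja}e_{ja}$ we have
\[[Q,we_{ij}]=\sum_{r\ne i}q_{ri}we_{rj}-\sum_{a\ne j}wq_{ja}e_{ia}.\]
This matrix agrees with $Z^{ij}(w)$ at all off-diagonal positions other
than $(i,j)$. After subtracting $Q$, we may assume that $Z^{ij}(w)$
vanishes at these positions.

\emph{Step 2: diagonal entries.} Let $n\notin\{i,j\}$, and
apply~\eqref{eq:entry} with $r=a$, where $(a,b)$ is $(i,n)$ or $(n,j)$.
The last two terms vanish by Step~1, so
$Z^{ij}_{aa}(w)w'=w'Z^{ij}_{bb}(w)$ for all $w'\in W^m$. By
Lemma~\ref{lem:centralizer}(1), all diagonal entries of $Z^{ij}(w)$ are
zero. Therefore $Z^{ij}(w)=d_{ij}(w)e_{ij}$ for some maps
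$d_{ij}:W^m\arr\E_{m+k}$, and for pairwise different $i,j,b$ we have
\[D^{ij,jb}(w,w')=\bigl(d_{ij}(w)w'+wd_{jb}(w')\bigr)e_{ib}.\]

\emph{Step 3: making all $d_{ij}$ equal.} For pairwise different
$i,j,a,b$, hypothesis (ii) gives
\[\bigl(d_{ij}(w)-d_{ia}(w)\bigr)w'=w\bigl(d_{ab}(w')-d_{jb}(w')\bigr).\]
As in Step~1, there are $q'_{ja}\in\E_k$, independent of $i$ and $b$,
such that
\[d_{ij}(w)-d_{ia}(w)=wq'_{ja},\qquad d_{ab}(w)-d_{jb}(w)=q'_{ja}w.\]
Put $q_1=0$ and $q_j=q'_{1j}$ for $j\ne 1$. The first identity, used
with $i\notin\{1,j,a\}$, shows that $q'_{ja}=q_a-q_j$. Subtracting the
diagonal matrix with entries $q_j$ replaces $d_{ij}(w)$ by
$d_{ij}(w)-q_iw+wq_j$. After this we have $d_{ij}=d_{ia}$ and
$d_{jb}=d_{ab}$ whenever both sides are defined. So all $d_{ij}$ are
equal to one map $d$, and $d(w)w'+wd(w')$ depends only on $ww'$.

\emph{Step 4: the operator $s$.} Let
$Y=\{vs^t:v\in\alb^m,\ 0\le t<2^{m+1}-2\}$. If $w\in Y$ and
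$v\in\alb^m$, then $ws$ and $sv=vs^{2^m}$ belong to $W^m$,
by~\eqref{eq:Wm}. The equality $(ws)v=w(sv)$ gives
\[\bigl(d(ws)-d(w)s\bigr)v=w\bigl(d(sv)-sd(v)\bigr).\]
By Lemma~\ref{lem:glue}, there is $q\in\E_k$ such that
\[d(ws)=d(w)s+wq,\qquad d(sv)=sd(v)+qv.\]
The operator $f=q(s-s^{2^k})^{-1}\in\E_k$ satisfies $[f,s]=q$,
by~\eqref{eq:shift}. Subtracting the diagonal matrix with all entries
equal to $f$ replaces $d(w)$ by $d(w)-[f,w]$. After this we have
$d(ws)=d(w)s$ for $w\in Y$, and $d(sv)=sd(v)$ for $v\in\alb^m$. In
particular, $d(vs^t)=d(v)s^t$ for $0\le t\le 2^{m+1}-2$. Since $d(v)$
has degree $m+k$, we obtain
\[d(v)s^{2^m}=d(vs^{2^m})=d(sv)=sd(v)=d(v)s^{2^{m+k}}.\]
Now~\eqref{eq:invertible} gives $d(v)=0$, and so $d=0$ on $W^m$.
\end{proof}

\subsection{Deformations of subgroups}

\begin{lemma}
\label{lem:step}
Let $l>m\ge 1$, and let $\rho:S_m\arr\U_1/\U_{l+m+1}$ be a homomorphism
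such that $\rho(g)\equiv g$ modulo $\U_l$ for all $g\in S_m$. Then
there is $u\in\U_1$ such that $\rho(g)\equiv ugu^{-1}$ modulo
$\U_{l+1}$ for all $g\in S_m$.
\end{lemma}

\begin{proof}
For $w\in W^m$ let $Z^{ij}(w)\in\A_l$ be the term of degree $l$ in
$\rho(E_{ij}(w))-E_{ij}(w)$. Take $g=E_{ij}(w)$ and $h=E_{ab}(w')$ with
$w,w'\in W^m$. Since $2l>l+m$, we have
\[[\rho(g),\rho(h)]=[g,h]+D^{ij,ab}(w,w')\]
up to terms of degree greater than $l+m$. Here $[g,h]$ has degree $2m$,
and $D^{ij,ab}(w,w')$ has degree $l+m$. The identity
$(g,h)=1+[g,h]g^{-1}h^{-1}$ now gives, with the same precision,
\[\rho\bigl((g,h)\bigr)=\bigl(\rho(g),\rho(h)\bigr)=(g,h)+D^{ij,ab}(w,w').\]
So $D^{ij,ab}(w,w')$ depends only on the element $(g,h)$, and vanishes
if $(g,h)=1$. By~\eqref{eq:steinberg}, the hypotheses of
Proposition~\ref{pr:linear} hold with $k=l-m$. Let $Q\in\A_k$ be as in
its conclusion, and put $u=1+Q$. Then
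\[uE_{ij}(w)u^{-1}\equiv E_{ij}(w)+[Q,we_{ij}]\equiv\rho(E_{ij}(w))\]
modulo $\U_{l+1}$, for all generators $E_{ij}(w)$ of $S_m$.
\end{proof}

It is essential that the constant $c$ below does not depend on $k$.

\begin{proposition}
\label{pr:local}
Let $L\le G$ be a subgroup containing $G\cap\U_{m_0}$ for some $m_0$.
There is $c\ge 1$ with the following property. If $k\ge c$, and
$\rho:L\arr\U_1/\U_{k+c}$ is a homomorphism such that $\rho(g)\equiv g$
modulo $\U_k$ for all $g\in L$, then there is $u\in\U_1$ such that
$\rho(g)\equiv ugu^{-1}$ modulo $\U_{k+1}$ for all $g\in L$.
\end{proposition}

\begin{proof}
For $L=G$ this is Lemma~\ref{lem:step} with $m=1$, and we may take
$c=2$. In general, let $H_n$ be the group generated by all $S_m$ with
$m\ge n$. We claim that $eH_{2n}e^{-1}\le H_n$ for every
$e=E_{ab}(\pm w_0)$, $w_0\in W$. Indeed, by~\eqref{eq:steinberg},
conjugation by $e$ maps every generator $E_{ij}(w)$ of $H_n$ with
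$(i,j)\ne(b,a)$ into $H_n$. A generator $E_{ba}(w)$ of $H_{2n}$ is a
commutator $(E_{br}(w'),E_{ra}(w''))$ of two such generators, which
proves the claim.

The group $L$ has finite index in $G$; let $g_1,\ldots,g_t$ generate
it. By the claim, there is $m\ge m_0$ such that
$g_iS_mg_i^{-1}\le H_{m_0}$ for all $i$. Since $S_m$ is finitely
generated, there is a finite set $J$ of integers $n\ge m_0$ such that
$m\in J$ and the group $H=\langle S_n:n\in J\rangle\le L$ contains all
$g_iS_mg_i^{-1}$. Let $M$ be a positive common multiple of the elements
of $J$, and put $c=3M+1$.

Let $k$ and $\rho$ be as in the statement. For every $n\in J$, apply
Lemma~\ref{lem:step} to $S_n$ successively for
$l=k,k+1,\ldots,k+2M$, conjugating $\rho$ after each step. This is
possible because $l>n$ and $l+n+1\le k+c$. We obtain $u_n\in\U_1$ such
that
\[\rho(h)\equiv u_nhu_n^{-1}\pmod{\U_{k+2M+1}}\qquad\text{for all $h\in S_n$}.\]
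Since $S_M\le S_m\cap S_n$, the element $u_m^{-1}u_n$ commutes with
$S_M$ modulo $\U_{k+2M+1}$. By Lemma~\ref{lem:centralizer}(2), it lies
in $\U_{k+M+1}$. Thus the homomorphism $\rho'(g)=u_m^{-1}\rho(g)u_m$
satisfies $\rho'(h)\equiv h$ modulo $\U_{k+M+1}$ for all $h\in H$.

For $h\in S_m$, both $h$ and $g_ihg_i^{-1}$ belong to $H$. Hence
\[g_ihg_i^{-1}\equiv\rho'(g_ihg_i^{-1})\equiv\rho'(g_i)h\rho'(g_i)^{-1}
\pmod{\U_{k+M+1}}.\]
Applying Lemma~\ref{lem:centralizer}(2) to a representative of
$g_i^{-1}\rho'(g_i)$, we get $\rho'(g_i)\equiv g_i$ modulo $\U_{k+1}$
for all $i$. So we can take $u=u_m$.
\end{proof}

\section{Profinite completion of $G_\omega$}

For a group $\Gamma$, let $\Phi(\Gamma)$ be the subgroup generated by
all commutators and $p$th powers, and let $\Phi^n(\Gamma)$ be the
result of applying $\Phi$ to $\Gamma$ $n$ times. If $\Gamma$ is
finitely generated, then $\Gamma/\Phi^n(\Gamma)$ is a finite $p$-group,
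and it is determined by the pro-$p$ completion of $\Gamma$.

\begin{theorem}
\label{th:main}
Let $L$ be a subgroup of finite index in $G_\omega$. Every finitely
generated residually-$p$ group whose pro-$p$ completion is isomorphic
to $\widehat L$ is isomorphic to $L$. In particular, $L$ is profinitely
rigid.
\end{theorem}

\begin{proof}
The second statement follows from the first, since $\widehat L$ is a
pro-$p$ group, and a residually finite group whose profinite completion
is pro-$p$ is residually-$p$.

Write $G=G_\omega$ and $P=P(T_\omega)$. By Corollary~\ref{cor:csp},
Proposition~\ref{pr:local} applies to $L$; let $c$ be the constant that
it provides. By the same corollary, $\widehat L$ is the open subgroup
$\overline L$ of $P$. Let $\Delta$ be a finitely generated
residually-$p$ group with pro-$p$ completion $\overline L$. We identify
$\Delta$ with a dense subgroup of $\overline L$.

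Write $\Delta=F_r/N$, where $F_r$ is free of finite rank. The group
$F_r/\Phi^c(F_r)$ is finite, so the image of $N$ in it is generated by
the image of a finite set $\Sigma\subset N$. Let $\Gamma$ be the
quotient of $F_r$ by the normal closure of $\Sigma$, and let
$\phi:\Gamma\arr\Delta\le\overline L$ be the natural epimorphism. Then
\begin{equation}
\label{eq:orders}
|\Gamma/\Phi^c(\Gamma)|=|\Delta/\Phi^c(\Delta)|=|L/\Phi^c(L)|.
\end{equation}

The Frattini subgroup of the finitely generated pro-$p$ group
$\overline L$ is open in $P$, so it contains $P\cap\U_k$ for some
$k\ge c$. By Proposition~\ref{pr:family}(c), there is a homomorphism
$\psi:\Gamma\arr G$ congruent to $\phi$ modulo $\U_k$. By the choice of
$k$, the group $\psi(\Gamma)$ is contained in $\overline L$ and is
dense in it. Applying Proposition~\ref{pr:family}(b) to $\psi(\Gamma)$
and to $L$, we get
\[\psi(\Gamma)=\overline L\cap G=L.\]
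By~\eqref{eq:orders}, the induced epimorphism
$\Gamma/\Phi^c(\Gamma)\arr L/\Phi^c(L)$ is an isomorphism. Hence
$\ker\psi\le\Phi^c(\Gamma)$. Proposition~\ref{pr:kernels} below shows
that $\ker\phi=\ker\psi$, and therefore $\Delta\cong L$.
\end{proof}

\begin{proposition}
\label{pr:kernels}
Let $L\le G$ and $c$ be as in Proposition~\ref{pr:local}. Let
$\psi:\Gamma\arr L$ be an epimorphism with
$\ker\psi\le\Phi^c(\Gamma)$. If a homomorphism $\phi:\Gamma\arr\U_1$ is
congruent to $\psi$ modulo $\U_c$, then $\ker\phi=\ker\psi$.
\end{proposition}

\begin{proof}
We show by induction that for every $k\ge c$ some $\U_1$-conjugate
$\phi_k$ of $\phi$ is congruent to $\psi$ modulo $\U_k$. Take
$\phi_c=\phi$, and suppose that $\phi_k$ has been found.

The group $\U_k/\U_{k+c}$ is abelian of exponent $p$, and $\U_c$ acts
on it trivially by conjugation. Consider the homomorphism
\[\theta:\Gamma\arr(\U_k/\U_{k+c})\rtimes(\U_1/\U_c),\qquad
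\theta(\gamma)=\bigl(\phi_k(\gamma)\psi(\gamma)^{-1},\ \psi(\gamma)\bigr).\]
Its target has a normal series of length $c$ with abelian factors of
exponent $p$. Hence $\theta$ is trivial on $\Phi^c(\Gamma)$, and in
particular on $\ker\psi$. This means that
$\phi_k(\ker\psi)\le\U_{k+c}$. So the reduction of $\phi_k$ modulo
$\U_{k+c}$ has the form $\rho\circ\psi$ for a homomorphism
$\rho:L\arr\U_1/\U_{k+c}$, and $\rho(g)\equiv g$ modulo $\U_k$. If $u$
is given by Proposition~\ref{pr:local}, then we can take
$\phi_{k+1}(\gamma)=u^{-1}\phi_k(\gamma)u$.

Since $\U_k$ is normal in $\U_1$, we conclude that
$\phi^{-1}(\U_k)=\psi^{-1}(\U_k)$ for all $k\ge c$. It remains to take
the intersection over $k$.
\end{proof}

Open subgroups of a profinite completion are the completions of the
subgroups of finite index. So Theorem~\ref{th:main} also determines the
commensurability class.

\begin{corollary}
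Let $\Delta$ be a finitely generated residually finite group. If
$\widehat\Delta$ and $\widehat{G_\omega}$ have isomorphic open
subgroups, then $\Delta$ and $G_\omega$ have isomorphic subgroups of
finite index.
\end{corollary}

\section{Property (T) and word growth}

For a ring $R$ with identity, let $\mathrm{EL}_5(R)$ be the group
generated by all $E_{ij}(f)$, $f\in R$. We will use three known facts.
\begin{itemize}
\item If $R$ is finitely generated, then $\mathrm{EL}_5(R)$ has
  property (T), see~\cite{EJ1}.
\item The Steinberg group $\mathrm{St}_5$ of a finite ring is finite,
  see~\cite{KaS}.
\item For an ideal $I$ of $R$, the normal closure in
  $\mathrm{EL}_5(R)$ of the matrices $E_{ij}(f)$, $f\in I$, is
  generated as a group by the matrices
  $E_{ji}(r)E_{ij}(f)E_{ji}(-r)$ with $r\in R$ and $f\in I$,
  see~\cite{Vas}.
\end{itemize}

\begin{proposition}
The groups $G(T)$, and in particular the groups $G_\omega$, have
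property \textup{(T)}.
\end{proposition}

\begin{proof}
Put $R_+=\bigoplus_{k\ge 1}R_k$, $R=\Fp\oplus R_+$, and $I=R_+^2$. The
ring $R$ is generated by $W$, and $R/I$ is finite. The group $G(T)$ is
generated by all $E_{ij}(f)$ with $f\in R_+$.

Let $H$ be the normal closure in $\mathrm{EL}_5(R)$ of the matrices
$E_{ij}(f)$, $f\in I$. Then $\mathrm{EL}_5(R)/H$ is a quotient of
$\mathrm{St}_5(R/I)$, so it is finite. For $f\in I$, the matrix
$E_{ij}(f)$ is a product of commutators $(E_{ia}(f'),E_{aj}(f''))$ with
$f',f''\in R_+$ and $a\notin\{i,j\}$. By~\eqref{eq:steinberg},
conjugation by $E_{ji}(r)$ maps $E_{ia}(f')$ and $E_{aj}(f'')$ into
$G(T)$. Hence $H\le G(T)$. So $G(T)$ has finite index in
$\mathrm{EL}_5(R)$, and inherits property (T).
\end{proof}

It follows that the groups $G_\omega$ are non-amenable and have
exponential growth. Unlike the groups of~\cite{Nek}, they are not
just-infinite. Indeed, since the $\lambda_j$ are transcendental, a sum
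$\sum_tf_ts^t$ with $f_t\in\free$ is zero on $V$ only if every $f_t$ is
zero on $N(T)$. So the substitution $s\mapsto 1$ is well defined on
$R$, and it gives a proper infinite quotient of $G(T)$. We do not know
whether a group of intermediate growth, or a just-infinite torsion
group, can be profinitely rigid.

\begin{thebibliography}{99}

\bibitem{Bla} G.~Blachar, \emph{Profinite rigidity of lamplighter
groups}, arXiv:2410.15945.

\bibitem{Bri} M.~R.~Bridson, \emph{Chasing finite shadows of infinite
groups through geometry}, arXiv:2504.11684.

\bibitem{BMRS} M.~R.~Bridson, D.~B.~McReynolds, A.~W.~Reid, and
R.~Spitler, \emph{Absolute profinite rigidity and hyperbolic geometry},
Ann. of Math. (2) \textbf{192} (2020), 679--719.

\bibitem{BR} M.~R.~Bridson and A.~W.~Reid, \emph{Relatively hyperbolic
groups, Grothendieck pairs, and uncountable profinite ambiguity among
fibre products}, arXiv:2507.15009.

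\bibitem{Ers} M.~Ershov, \emph{Golod--Shafarevich groups: a survey},
arXiv:1206.0490.

\bibitem{EJ1} M.~Ershov and A.~Jaikin-Zapirain, \emph{Property (T) for
noncommutative universal lattices}, Invent. Math. \textbf{179} (2010),
303--347.

\bibitem{EJ2} M.~Ershov and A.~Jaikin-Zapirain, \emph{Groups of
positive weighted deficiency and their applications}, J. Reine Angew.
Math. \textbf{677} (2013), 71--134.

\bibitem{Gol} E.~S.~Golod, \emph{On nil-algebras and finitely
approximable $p$-groups}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{28}
(1964), 273--276.

\bibitem{GS} E.~S.~Golod and I.~R.~Shafarevich, \emph{On the class
field tower}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{28} (1964),
261--272.

\bibitem{GPS} F.~J.~Grunewald, P.~F.~Pickel, and D.~Segal,
\emph{Polycyclic groups with isomorphic finite quotients}, Ann. of
Math. (2) \textbf{111} (1980), 155--195.

\bibitem{Hod} W.~Hodges, \emph{Building models by games}, Cambridge
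University Press, 1985.

\bibitem{KK} H.~Kammeyer and S.~Kionke, \emph{Infinite groups from the
profinite point of view}, arXiv:2506.08755.

\bibitem{KaS} M.~Kassabov and M.~Sapir, \emph{Nonlinearity of matrix
groups}, J. Topol. Anal. \textbf{1} (2009), 251--260.

\bibitem{KV} O.~Kharlampovich and A.~Vdovina, \emph{Grothendieck pairs,
profinite rigidity and splitting epimorphisms}, arXiv:2612.37872.

\bibitem{KiS} S.~Kionke and E.~Schesler, \emph{Amenability and
profinite completions of finitely generated groups}, arXiv:2106.08742.

\bibitem{Nek} V.~Nekrashevych, \emph{An uncountable family of
3-generated groups with isomorphic profinite completions},
arXiv:1303.5782.

\bibitem{NS} N.~Nikolov and D.~Segal, \emph{Constructing uncountably
many groups with the same profinite completion}, arXiv:2107.08877.

\bibitem{NW} N.~Nikolov and J.~Wykowski, \emph{The profinite rigidity
of torsion-free lamplighter groups}, arXiv:2512.19295.

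\bibitem{Pyb} L.~Pyber, \emph{Groups of intermediate subgroup growth
and a problem of Grothendieck}, Duke Math. J. \textbf{121} (2004),
169--188.

\bibitem{RZ} L.~Ribes and P.~Zalesskii, \emph{Profinite groups},
Springer-Verlag, Berlin, 2000.

\bibitem{Vas} L.~N.~Vaserstein, \emph{On the normal subgroups of
$\mathrm{GL}_n$ over a ring}, Algebraic $K$-theory, Evanston 1980,
Lecture Notes in Math. \textbf{854}, Springer, 1981, 456--465.

\bibitem{Wei} A.~Weil, \emph{Remarks on the cohomology of groups}, Ann.
of Math. (2) \textbf{80} (1964), 149--157.

\bibitem{Wyk1} J.~Wykowski, \emph{Profinite rigidity over Noetherian
domains}, arXiv:2502.10278.

\bibitem{Wyk2} J.~Wykowski, \emph{The profinite rigidity of free
metabelian groups}, arXiv:2503.10321.

\end{thebibliography}

\end{document}
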